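# Finite Time Blow-up for the Broadwell Model in the Plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct nonnegative solutions of the two-dimensional Broadwell model, with bounded and compactly supported initial data, which blow up in finite time. We also identify the slowest possible type of blow-up. The quantity $(T-t)\|u(t)\|$ must exceed some positive power of $|\ln(T-t)|$ along a sequence of times, and for every $\kappa>0$ there is a blow-up solution for which it is $O(|\ln (T-t)|^\kappa)$.

## 1 - Introduction

Consider a gas in the plane whose particles travel with the velocities
$$\mathbf c_1=(1,1),\qquad \mathbf c_2=(1,-1),\qquad \mathbf c_3=(-1,-1),\qquad \mathbf c_4=(-1,1).$$
In the Broadwell model, the four densities satisfy
$$\partial_tu_i+\mathbf c_i\cdot\nabla u_i=(-1)^i(u_1u_3-u_2u_4),\qquad u_i(0,x)=\bar u_i(x)\ge 0. \tag{1.1}$$
We take bounded Borel data and write $\|\cdot\|$ for the sup norm. A solution is a Borel function, bounded on compact time intervals, which satisfies (1.1) in integral form along every characteristic. It is unique and nonnegative, and it can be continued as long as it stays bounded.

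For discrete velocity models, global existence is classical in one space dimension [1, 8] and for small data [2]. Illner [6] found solutions which become unbounded as $t\to\infty$. The question of finite time blow-up for (1.1) was studied by Bressan and Fonte [3]. Their main theorem shows that, if a continuous solution has a first blow-up point at time $T$, then
$$\limsup_{t\to T-}\ \frac{(T-t)\,\|u(t)\|}{\ln|\ln (T-t)|}\ \ge\ \frac14. \tag{1.2}$$
They also outlined a scenario in which narrow packets of particles keep each other confined. We know of no later improvement of (1.2), and of no example of blow-up for (1.1). The preprint [7] asserts, for a boundary value problem, that the solution never exceeds the supremum of its data. This cannot hold: at a point where $\bar u_1=\bar u_2=\bar u_4=\|\bar u\|>\bar u_3$, the density $u_1$ increases along its characteristic.

Our first result (Theorem 1) replaces the double logarithm by a power of the logarithm. Blow-up at time $T$ requires
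$$\limsup_{t\to T-}\ \frac{(T-t)\,\|u(t)\|}{|\ln (T-t)|^{\kappa}}=\infty\qquad\text{for all }\ \kappa<\frac1{1+2eT\|\bar u\|}. \tag{1.3}$$
Our main result (Theorem 2) is that blow-up does occur. For every $\kappa>0$ there are bounded, compactly supported data whose solution blows up at a finite time $T$, with
$$\|u(t)\|=O(1)\cdot\frac{|\ln(T-t)|^\kappa}{T-t}. \tag{1.4}$$
Thus a bound $|\ln(T-t)|^{o(1)}/(T-t)$ rules out blow-up for all data, while no fixed positive power of the logarithm does.

The data in Theorem 2 are discontinuous. We deduce that the sup norm can also blow up for bounded smooth data. The case of continuous data with compact support is not settled here, and is discussed in the last section.

The monotonicity of line integrals, and the picture of packets deflecting other packets, come from [3]. The hierarchy by which coarse packets repair the errors of finer ones is similar in spirit to the error correction of Gács [4].

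## 2 - Characteristic planes

Fix a point of space-time, say $(T,0)$. In the variables $X_0=(x_1+x_2)/2$, $X_1=(x_1-x_2)/2$, particles move along the axes with unit speed. For $\sigma=(\sigma_0,\sigma_1)\in\{\pm1\}^2$ set
$$a_\sigma=\tfrac12\,(t-T+\sigma_0X_0+\sigma_1X_1).$$
The indices of $\sigma_k$ and $X_k$ are read modulo 2, and $\iota_k$ changes the sign of $\sigma_k$. The **frame** $(\sigma,k)$ consists of the functions
$$a=a_\sigma,\quad b=a_{\iota_k\sigma},\quad c=a_{\iota_{k-1}\sigma},\quad d=a_{-\sigma},\qquad\text{so that}\quad a+d=b+c=t-T .$$
Along a characteristic, two of them are constant and the other two increase at unit rate. Call $p,q,w,r$ the densities of the particles which preserve $(a,c)$, $(a,b)$, $(b,d)$, $(c,d)$ respectively. In the variables $(a,b,c)$, system (1.1) reads
$$\partial_bp=-Q,\quad \partial_cq=Q,\quad(\partial_a+\partial_c)w=-Q,\quad(\partial_a+\partial_b)r=Q,\qquad Q=pw-qr. \tag{2.1}$$
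The **lane** of a $p$- or $w$-particle is the number $c-a=d-b$. The lane of a $q$- or $r$-particle is $b-a=d-c$. Only opposite particles in the same lane collide. Note that a beam $q(a,b)$ in the frame $(\sigma,k)$ is a beam $p(a,c)$ in the frame $(\sigma,k+1)$, and a beam $w(b,d)$ in the frame $(\iota_{k+1}\sigma,k+1)$.

Given $w$ and $r$, the first two equations in (2.1) are the forward equations of a Markov process. A particle stays in a plane $a=$ const, switches from state $p$ to state $q$ at rate $w$, and switches back at rate $r$. We call $\int(p+q)\,db$ the **mass** of a segment of this plane at a fixed time. The same applies to the other three families of planes. Let
$$\Gamma=\{0\le t<T,\ \ a_\sigma\le 0\ \text{for all }\sigma\}=\{0\le t<T,\ \ |x_1|,|x_2|\le T-t\}.$$
No particle enters $\Gamma$, so the mass of the section of $\Gamma$ by any of these planes is nonincreasing in time.

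**Lemma 1.** *In a plane $a=$ const, consider a triangle bounded by two backward characteristics and a base at time $t_1$. The integral of $p$ along the $q$-characteristic side is at most the mass of the base, and likewise with $p,q$ exchanged. If at time $t_1$ all sections of $\Gamma$ have mass $\le1/2$, then at later times $u$ is bounded on $\Gamma$ by twice its supremum on $\Gamma\cap\{t=t_1\}$.*

**Proof.** The first statement follows by integrating $\partial_bp+\partial_cq=0$ over the triangle. For the second, let $S$ be the supremum of $u$ on $\Gamma\cap\{t_1\le t\le t_2\}$, with $t_2<T$. Then $q\le q|_{t_1}+\int pw\,dc\le q|_{t_1}+S/2$, and the same holds for each component. ∎

## 3 - A lower bound on the blow-up rate

**Theorem 1.** *Let $u$ be a locally bounded solution on a neighborhood of $\Gamma$ in $\{0\le t<T\}$, and set $M=2T\|\bar u\|$. Assume that*
$$u_i(t,x)\le C_0\,\frac{|\ln (T-t)|^\kappa}{T-t},\qquad i=1,\dots,4, \tag{3.1}$$
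*on $\Gamma$ for $t$ close to $T$, where $0\le\kappa<1/(1+eM)$. Then $u$ is bounded on $\Gamma$. If $u$ is continuous, it is bounded near $(T,0)$. If (3.1) holds for all $x\in\mathbb R^2$, the solution extends beyond time $T$.*

**Proof.** Set $\ell=1+eM$.

STEP 1: Escape probabilities. Fix a plane $a=$ const $\le0$, and let $m(s)\le M$ be the mass of its section at time $T-s$. Let $n\ge1$ and $|a|\le e^{-n}s$. We claim that, if $u\le k/s$ on this section, then
$$m(e^{-n}s)\le m(s)-e^{-n\ell}\big(m(s)-6ke^{-n}\big). \tag{3.2}$$
We work in the region $b,c\le0$, $e^{-n}s\le-(b+c)\le s$. Let $\phi_p(b,c)$ and $\phi_q(b,c)$ be the probabilities that a particle starting at $(b,c)$, in the indicated state, leaves $\Gamma$ by time $T-e^{-n}s$. Define the subsets of $[-s,0]$
$$E_i=\{c:\ \inf_b\phi_p(b,c)<e^{-i\ell}\},\qquad E_i'=\{b:\ \inf_c\phi_q(b,c)<e^{-i\ell}\}.$$
Take $c\in E_{i+1}$ with $c<-e^{-n}s$, and $b_0$ with $\phi_p(b_0,c)<e^{-(i+1)\ell}$. Setting $z(b)=\int_{b_0}^bw\,db$, we have
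$$\phi_p(b_0,c)=e^{-z(0)}+\int_{b_0}^0\phi_q\,e^{-z}\,w\,db .$$
Hence $z(0)>\ell$ and $\int_{\{z\le\ell\}}\phi_q\,w\,db<e^{-i\ell}$. By Chebyshev's inequality, $\int_{E_i'}w\,db\ge\ell-1=eM$.

On the other hand, Lemma 1 in the planes $b=$ const gives $\int w\,dc\le M$. By Fubini's theorem,
$$|E_{i+1}|\le e^{-n}s+|E_i'|/e.$$
The same holds with $E,E'$ exchanged. Therefore $|E_n|+|E_n'|\le6e^{-n}s$. At time $T-s$, the corresponding particles have mass at most $6ke^{-n}$. All others escape with probability at least $e^{-n\ell}$. This proves (3.2).

STEP 2: Decay of the masses. Choose $\kappa<\kappa'<1/\ell$. For large $\tau$, apply (3.2) with $n=\lfloor\kappa'\ln\tau\rfloor$, $k=C_0\tau^\kappa$ and $s=e^{-\tau+in}$, $1\le i\le\tau/2n$. For every plane which meets $\Gamma$ at time $T-e^{-\tau}$ we obtain
$$m(e^{-\tau})\le6eC_0\tau^{\kappa-\kappa'}+M\exp\big(-\tau^{-\kappa'\ell}\lfloor\tau/2n\rfloor\big).$$
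For $\tau$ large this is less than $1/4$, and Lemma 1 bounds $u$ on $\Gamma$.

If $u$ is continuous, the sections of a slightly larger pyramid have mass $\le 1/2$ at the same time, and Lemma 1 applies there. If (3.1) holds on $\mathbb R^2$, one value of $\tau$ works for all vertices $(T,x)$, so $u$ is bounded up to time $T$. ∎

## 4 - Blow-up by repeated reflections

**Theorem 2.** *For every $\kappa>0$ there are nonnegative, bounded, compactly supported data such that the solution of (1.1) exists for $0\le t<1$ and satisfies*
$$\lim_{t\to1-}\|u(t)\|_{L^\infty}=\infty,\qquad\|u(t)\|\le C\,\frac{(1+|\ln(1-t)|)^\kappa}{1-t}.$$

**Corollary 1.** *There are uniformly bounded $C^\infty$ data $\bar u^n\ge 0$, supported in a fixed ball, whose solutions admit no common bound for $t\le1$. There are bounded $C^\infty$ data $\bar u\ge0$ whose solution leaves $L^\infty(\mathbb R^2)$ in finite time.*

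Indeed, let $\bar u^n$ be mollifications of the data in Theorem 2. If a subsequence of the solutions were bounded on $[0,1]$, Gronwall's inequality in $L^1$ would give the same bound for $u$ almost everywhere. For the second statement, add up widely separated translates of the $\bar u^n$.

The proof of Theorem 2 rests on the following operation. A beam of $p$-particles hits a beam of $w$-particles, the *mirror*, whose coordinates $b$ fill a short interval $J$. The reflected particles keep their coordinate $a$ and leave with $b\in J$. The mass of each plane $a=$ const is thus compressed. The reflected beam can be compressed again, or it can serve as a mirror.

The mass of a plane never increases, so the losses over arbitrarily many reflections must be summable. For this reason, behind each mirror we place a sequence of coarser ones which catch the transmitted particles. Moreover, every mirror must itself be produced by earlier reflections. The arrangement is described in Section 5, and the estimates are proved in Section 6. We first study one reflection.

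**Lemma 2.** *Let $\bar p(a,c)$ and $\bar w(b,d)$ be bounded and nonnegative, vanishing outside bounded sets $I\times H$ and $J\times K$. Set $m(a)=\int\bar p\,dc$, and assume that for all $c,y$*
$$\bar w\le\rho,\qquad\rho\!\int\! m\,da\le\nu,\qquad\int\!\bar p(a,c)\,da\le\theta,\qquad\int\!\bar p(a,a+y)\,da\le\theta,\qquad\nu\theta\le\tfrac18 .$$
*Then (2.1) has a global bounded solution with $(p,q,w,r)=(\bar p,0,\bar w,0)$ at early times. The products $pw$ and $qr$ vanish outside the **box** $\{a\in I,\,b\in J,\,c\in H,\,d\in K\}$, and*
$$q\le2\rho\,m(a),\qquad r\le2\rho\theta,\qquad\int r\,dc\le2\nu, \tag{4.1}$$
$$0\le p-\bar p\,e^{-\int_{-\infty}^bw\,db}\le4\rho^2|J|\theta\,m(a),\qquad\bar w\,e^{-\theta(1+4\rho|J|\nu)}\le w\le\bar w+4\nu\theta\rho. \tag{4.2}$$

**Proof.** A plane which initially carries no mass never does. This gives the statement on the box.

As long as $w\le2\rho$, Lemma 1 in the planes $a=$ const and $c=$ const gives $q\le2\rho\,m(a)$ and $r\le2\rho\int\bar p(a,c)\,da$. This is (4.1). Hence $qr\le4\rho^2\theta\,m(a)$, and integration along characteristics gives (4.2). In particular $w\le3\rho/2$, so the bounds persist for all times. ∎

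The next lemma uses a classical logarithmic substitution (see [5]).

**Lemma 3.** *Let $F(a,c)\ge0$ be bounded, with compact support in $\{a\ge a_0\}$. Let $\partial_cq=\partial_ar=F-qr$, with no incoming particles, and set $\psi(a)=\int_{a_0}^aq(a',\infty)\,da'$. Then*
$$e^{-\psi(a)}\int F(a,c)\,dc\le q(a,\infty)\le\int F(a,c)\,dc .$$
*If $F\ge F_0$ on a rectangle $[a_0,a]\times\Phi$, then $\psi(a)\ge\sqrt{z}-1$, where $z=F_0(a-a_0)|\Phi|$.*

**Proof.** Write $q=\partial_a\Psi$ and $r=\partial_c\Psi$, with $\Psi=0$ upstream. Then $V=e^\Psi\ge 1$ solves $\partial_a\partial_cV=FV$. Hence $qV=\int_{-\infty}^cFV\,dc$, which gives the lower bound on $q$. The upper bound is clear. Iterating $V=1+\iint FV$ yields $e^{\psi(a)}\ge\sum_n z^n/(n!)^2\ge\cosh\sqrt z$. ∎

## 5 - The arrangement of the mirrors

Fix an integer $R\ge10/\kappa$, and let $\varepsilon>0$ be small, depending on $R$. The constants implied by $O(\cdot)$, $\lesssim$ and $\asymp$ are absolute. Set
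$$\mu_i=\varepsilon^{10i-9}\ \gg\ s_i=\varepsilon^{10i-8}\ \gg\ h_i=\varepsilon^{10i-7}\ \gg\ g_i=\varepsilon^{10i}\ \gg\ \mu_{i+1},$$
$$N=\varepsilon^{-1/4},\qquad B=\varepsilon^{-R},\qquad D_k=\lfloor\log_B\max\{k,1\}\rfloor,\qquad\Lambda_k=k+10+D_k .$$
We shall often use the inequalities $D_k\le D_{k+4}\le D_k+1$.

Positions will be combinations of the $\mu_i$ and $s_i$ with bounded integer coefficients, called digits. If two positions differ by $O(h_l)$, their digits of index $\le l$ agree. A **marker** $\xi$ is a finite combination of the $\mu_i$ alone. Its **lead** is the index of its first nonzero digit, and $[\xi]_l$ is obtained by deleting the terms with $i>l$.

### Addresses

We use a finite set of **colours**, which are distinct powers of 20. An **address** $\omega$ consists of a pair of signs $\sigma$ and a finitely supported sequence $(\omega_i)_{i\in\mathbb Z}$ of colours and zeros. The address $[\omega]_l$ has the same signs, and the entries with $i>l$ are replaced by zero.

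Let $\sigma^{(i)}$ be obtained from $\sigma$ by applying $\iota_n$ for each $n\le i$ with $\omega_n\ne0$. With $\langle\sigma\rangle=(\sigma_0+\sigma_1)/2$, define
$$A(\omega)=\sum_i\big(\langle\sigma^{(i-2)}\rangle-\langle\sigma\rangle-3\big)\,\omega_i\,s_i .$$
Suppose that the address $v$ has signs $\sigma$ and vanishes for $i\le k$. We write $M_k^\chi v$ for the address obtained by putting the colour $\chi$ at place $k$ and replacing $\sigma$ by $\iota_k\sigma$. Directly from the definition,
$$\gamma_k^\chi(v):=A(M_k^\chi v)-A(v)=-3\chi s_k+\sigma_k\sum_{i\ge k+2}v_is_i,\qquad\gamma_{k-1}^{\chi'}(M_k^\chi v)=\gamma_{k-1}^{\chi'}(v). \tag{5.1}$$

### Mirrors

There are three kinds of mirrors. The particles which will form a mirror at stage $n$ are reflected by *guides* at the stages $k\le n-3$. At stage $n-2$ they are isolated by a *selector*. At stage $n-1$ they are put into the required lanes by *preparers*. Guides and selectors are called **thick**, and reflect almost everything they meet. Preparers reflect only a small fraction.

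Formally, a **mirror** $\mathfrak m$ is a list of data:

- a kind, a stage $k\in\mathbb Z$, a level $l$, and an index $l^*\le l$;
- a target address $v=[v]_l$, vanishing for $i\le k$, and a colour $\chi$, which define its address $\omega=M_k^\chi v$;
- a marker $\xi$, with lead $L$;
- at most four **windows** $(\chi',l',\eta)$, each consisting of a colour, an index and a marker.

Its **rank** is
$$j=\min\{L+2,\ \Lambda_{k-3}+3\}.$$
Its **shape** consists of the kind, the number $l-j$, the marker $\xi$ and, except for guides, the marker $\eta$ of its only window. In the shape, all indices are counted from $l$.

Shapes do not involve colours, and Lemma 4 shows that they lie in a fixed finite set. We reserve one colour $\chi_\sigma$ for each $\sigma$, and a further colour for each pair (shape, signs). Call $\chi(\mathfrak m)$ the colour attached to the shape of $\mathfrak m$ and the signs of its address. For fixed signs we impose the following order.

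**(O)** A shape with a lexicographically smaller marker $\xi$ receives a larger colour. For equal markers, a larger value of $l-j$ receives a larger colour.

The family of mirrors is generated by three rules. Equal lists are identified, and $l^*=l$ for thick mirrors.

**(G)** Let $k+10\le l\le\Lambda_k$, and let $v=[v]_l$ have signs $\sigma$ and vanish for $i\le k+2$. There is a guide with stage $k$, level $l$, target $v$, colour $\chi_\sigma$ and marker $\mu_{l-2}$. Its windows are $(\chi_\sigma,l,0)$ and
$$(\chi_\sigma,\ l',\ \mu_{l'-2})\qquad\text{for}\quad l-2\le l'\le l,\quad k+9\le l'\le\Lambda_{k-1}.$$

Next, let $\mathfrak m$ be any mirror, with stage $n$, rank $j$, marker $\xi$, and address $\omega$ with signs $\sigma$. Set $\zeta=[\xi]_j$. Then $\mathfrak m$ is a **parent** of the following mirrors, all of which have level $j$ and target $[\omega]_j$.

**(S)** A selector of stage $n-2$, with colour $\chi(\mathfrak m)$, marker $\mu_{j-4}$ and window $(\chi_\sigma,\ j-3,\ \mu_{j-5}-\zeta)$.

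**(P)** For each window $(\chi',l',\eta)$ of $\mathfrak m$, a preparer of stage $n-1$, with colour $\chi'$, marker $[\xi+\eta]_j$, index $l^*=\min\{l',j\}$ and window $(\chi(\mathfrak m),\ j,\ \mu_{j-4}-\zeta)$.

The kind of a mirror can be read from its target. Preparers have $v_{k+1}\ne0$, selectors have $v_{k+1}=0\ne v_{k+2}$, and guides have $v_{k+1}=v_{k+2}=0$.

**Lemma 4.**

*(i) For every mirror, $\xi$ and the nonzero markers $\eta$ have a positive leading digit, and*
$$\max\{k+8,\,l-5\}\le L\le\Lambda_{k+1}-2,\qquad\max\{L,\,k+10,\,l-3\}\le j\le l^*\le l\le\Lambda_k+2 .$$

*(ii) A selector has $j\le l-2$. A preparer whose parent has level $l_0$ and is not a guide has $j\le l_0-2$.*

*(iii) All shapes lie in a finite set independent of $\varepsilon$ and $R$.*

*(iv) Let two mirrors of stage $k$ have addresses with the same signs and the same entries up to $k+3$. If their markers agree up to the smaller of their ranks, then all their data coincide, except possibly the later entries of the address.*

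**Proof.** We prove (i) and (ii) by induction along the rules. A guide has $L=l-2$ and $j\in\{l-1,l\}$. A selector has $L=l-4$ and $k+12\le l\le\Lambda_{k-1}+3$. A preparer has $k+11\le l\le\Lambda_{k-2}+3$.

In rules (S) and (P), the lead of $\zeta$ is at least $j-2$. Hence a nonzero window marker has a positive leading digit. Its lead is $l'-2$ for a thick mirror and $l-4$ for a preparer, and is always at least $\max\{k+7,l-5\}$. It follows that the lead of a preparer is the smaller of the leads of the two markers $\xi,\eta$ of its parent. These facts give the stated inequalities. In particular, if $l^*<l$, the parent is thick and $L\le l^*-2$, so that $j\le l^*$.

(iii) By (i), the term $\mu_i$ occurs only in mirrors with level in $[i,i+5]$. Along a line of descent the level does not increase, and by (ii) it drops by at least 2 in three generations. So $\mu_i$ occurs in boundedly many generations. In each of them its largest coefficient is at most doubled and increased by one.

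(iv) Since $L\le j$, the two mirrors have the same $L$ and $j$. The given entries determine the kind of the mirror and, for a preparer, the kind of its parent. We recover the other data in each case.

- *A guide* has $l=L+2$.
- *A selector* has $l=L+4$. Its colour gives the shape of its parent, and hence $\zeta$.
- *A preparer of a selector.* The selector has level $L+5$ and colour $\omega_{k+1}$. It is determined as in the previous case.
- *A preparer of a guide of level $l_0$.* Here $\xi=\mu_{l_0-2}+\eta$. All indices in this sum are at most $l_0-2\le\min\{L+2,\Lambda_{k+1}-2\}\le j$. So $\xi$ is known, and it determines $l_0$ and the window.
- *A preparer of a preparer.* Let the latter come from the window $(\chi',l',\eta_0)$ of a mirror $\mathfrak m_0$, with level $l_0$ and rank $j_0$. Then $\omega_k=\chi(\mathfrak m_0)$ and $\xi=[\mu_{j_0-4}+\eta_0]_l$. If $\mathfrak m_0$ is not a guide, its shape and $L$ determine all that is needed. If it is a guide, then $L=j_0-4$, which with the shape gives $l_0$. For $\eta_0\ne0$ we have $l'\le\min\{l_0,\Lambda_{k+1}\}\le j_0$, whence $l'-2\le j$. So $\eta_0$ is known as well. ∎

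A **unit** is a maximal set of mirrors with the same $j$, $[\omega]_j$ and $[\xi]_j$. By (iv), its members differ only in the entries $\omega_i$ with $j<i\le l$, so there are $O(1)$ of them. The parents of a selector or of a preparer form exactly one unit. Each stage has finitely many mirrors.

A preparer with $j=l$ is called **tight**. By (ii), the preparer of a tight mirror is not tight.

### Positions

Let $\mathfrak m$ have stage $k$ and target signs $\sigma$. We describe it in the frame $(\sigma,k)$. Its centre $\beta$, and the centre $y$ of a window, are
$$\beta=A([\omega]_{l^*})-\sigma_{k-1}\sum_{i>l^*}v_is_i+\xi,\qquad y=A(M_{k-1}^{\chi'}[v]_{l'})-A(v)+\eta .$$
Since $l^*=l$ or $l'=l$, formula (5.1) gives
$$\delta:=\beta+y=A\big(M_{k-1}^{\chi'}[\omega]_{\min\{l',l^*\}}\big)+\sigma_k\sum_{i>l'}v_is_i+\xi+\eta . \tag{5.2}$$
Thus $\delta$ is within $O(\mu_{j+1})$ of the centre of the preparer of this window.

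The **width** $W$ is $g_l$ for a guide and $h_l$ otherwise. To each window we attach the intervals
$$Y=y+[-2W,2W],\qquad K=\delta+[-6W,6W],$$
where $6W$ is replaced by $3W$ if $\mathfrak m$ is tight. The set $J$ of planes of $\mathfrak m$ is defined as follows:

- for a guide, $J=\beta+[-h_{l+3},h_{l+3}]$;
- for a selector, $J=\beta+[-h_l,h_l]$;
- for a preparer, $J$ is the union of the intervals $K$ of the corresponding window of all its parents.

A preparer with tight parents has $J\subset\beta+[-4W,4W]$. Every other preparer has $J\subset\beta+O(\varepsilon W)$. Consequently, in all cases,
$$J+Y\subset K,\qquad J\subset A([\omega]_j)+[\xi]_j+O(\varepsilon h_j). \tag{5.3}$$
For distinct mirrors whose addresses have the same signs, the convex hulls of the sets $J$ are disjoint. For different units this follows from (5.3) and Lemma 4(iv). Within a unit, the centres differ by $\gtrsim s_l$.

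Let $K^+$ be the union of the sets $J$ of the preparers of $\mathfrak m$. The mirror will be a beam of $w$-particles supported in $J\times K^+$.

The **cargo** of a selector or preparer is the unit of its parents. The cargo of a guide consists of all mirrors whose address truncates at $l$ to $v$ and whose marker has lead $>l$. Such mirrors have rank $\ge l+3$. Let $I$ be the union of the sets $J$ of the cargo. By (5.3),
$$I\subset A(v)+O(\mu_{l+1})\ \text{ for a guide},\qquad I\subset A(v)+\zeta+O(\varepsilon h_l)\ \text{ otherwise}.$$

Each window is **fed** by thick mirrors of stage $k-1$, as follows.

- The window of a preparer is fed by the selector with the same parents.
- A window with $\eta\ne0$ of a thick mirror is fed by the guide with level $l'$ and target $[v]_{l'}$.
- The window with $\eta=0$ of a guide is fed by all guides of level $\ge l+3$ whose target truncates at $l$ to $v$.

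Let $H$ be the union of the sets $J$ of the feeders. The formulas above show that $H-I$ is contained in the union of the intervals $Y$. The **box** of $\mathfrak m$ is $\{a\in I,\,b\in J,\,c\in H,\,d\in K^+\}$. On it,
$$a=O(s_{k+1}),\qquad b=-3\chi s_k+O(s_{k+1}),\qquad -c,\ -d,\ T-t\ \asymp\ s_{k-1}. \tag{5.4}$$

The next lemma will exclude collisions outside the boxes.

**Lemma 5.** *Let $\mathfrak m$ and $\tilde{\mathfrak m}$ denote distinct mirrors of stage $k$, with the same target signs.*

*(i) If they lie in one unit, then $K^+-J$ meets no interval $\tilde Y$.*

*(ii) Let $c-a\in K^+-J$. Assume either that $(a,c)\in I(\mathfrak g)\times J(\mathfrak g)$ for a thick mirror $\mathfrak g$ of stage $k-1$ with the same target signs, or that $(a,c)\in\tilde I\times\tilde H$ and $\tilde J<J$. Then $(a,c)\in I\times H$.*

*(iii) If $J-I$ meets $\tilde J-\tilde I$, then both mirrors are preparers and, up to exchanging them, $I<\tilde I$ and $H<\tilde H$.*

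**Proof.** Fix a window of $\mathfrak m$, and regard $\beta,y,\delta$ as functions of the target. The corresponding elements of $K^+-J$ have the form $\delta(v')-\beta(v)+O(h_l)$, where $v'$ is the target of a member of the unit. We claim that, for any $v''=[v'']_l$ with the same signs and vanishing for $i\le k$,
$$\delta(v')-\beta(v)=y(v'')+O(h_l)\quad\Longrightarrow\quad v''=v. \tag{5.5}$$
For $i>k$, the coefficient of $s_i$ in each of $\beta,y,\delta$ is $v_i$ times an integer of modulus $\le5$, which depends only on the signs and the earlier entries. This integer is nonzero, except for $\delta$ when $i>l^*$.

Suppose that the first index at which $v,v',v''$ do not all agree is some $i\le l^*$. Then $\alpha v_i+\alpha'v_i'+\alpha''v_i''=0$, where the coefficients are nonzero integers of modulus $\le 5$ and sum zero. This is impossible, because the largest entry has a nonzero total coefficient and is at least 20 times any smaller entry. Therefore the three addresses agree up to $l^*$. It follows that $\delta(v')=\delta(v)$ and $y(v)=y(v'')+O(h_l)$, which proves (5.5). Since different windows have different markers, (i) follows.

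(ii) Consider the first alternative. Comparing colours, $\mathfrak g$ is a selector if $\mathfrak m$ is a preparer, and a guide otherwise.

If $\mathfrak g$ is a selector with level $l''$ and target $v''$, then
$$c-a=\gamma_{k-1}(v'')+\mu_{l''-4}-\zeta''+O(h_{l''}).$$
The markers give $l''=l$ and $\zeta''=\zeta$, and (5.5) gives $v''=v$. So $\mathfrak g$ and $\mathfrak m$ have the same parents.

If $\mathfrak g$ is a guide of level $l''$, let $a$ belong to a mirror $\mathfrak n$ with address $\omega''$ and marker $\xi''$. Then
$$c-a=A(M_{k-1}[\omega'']_{l''})-A([\omega'']_{l''+3})+\mu_{l''-2}-[\xi'']_{l''+3}+O(h_{l''+3}).$$
For a window with $\eta\ne0$, the markers give $l''=l'$. They also give $[\xi'']_l=0$ if $\mathfrak m$ is a guide, and $[\xi'']_l=\zeta$ if it is a selector. For $\eta=0$ they give $l''\ge l+3$. In each case (5.5) yields $[\omega'']_l=v$. Thus $\mathfrak g$ feeds $\mathfrak m$, and $\mathfrak n$ is in the cargo of $\mathfrak m$. For a selector, the last step uses Lemma 4(iv).

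The second alternative reduces to the first, unless $\tilde{\mathfrak m}$ is a guide and $c$ belongs to a feeder of its window with $\eta=0$. In that case $c-a=\gamma_{k-1}(\tilde v)+O(\mu_{\tilde l+1})$, so $\mathfrak m$ is a guide too.

- If $l\le\tilde l$, the markers force $\eta=0$, and (5.5) gives $[\tilde v]_l=v$. Hence $(a,c)\in I\times H$.
- If $l>\tilde l$, the targets agree up to $\tilde l-2$. Then $\tilde\beta-\beta=\mu_{\tilde l-2}+O(\mu_{\tilde l-1})$, contrary to $\tilde J<J$.

(iii) The two mirrors have the same colour and target signs, so both are thick or both are preparers. For a thick mirror, $J-I$ lies within $O(h_l)$ of $\gamma_k(v)+\mu_{l-2}$ or of $\gamma_k(v)+\mu_{l-4}-\zeta$. These digits determine the mirror. Hence both are preparers.

Let $\mathfrak n,\tilde{\mathfrak n}$ be parents of $\mathfrak m,\tilde{\mathfrak m}$. In the rest of the proof, $l,j,l',\eta$ refer to these parents and to the windows being prepared. The markers $\eta,\tilde\eta$ agree up to $\min\{l,\tilde l\}$. The targets of $\mathfrak n,\tilde{\mathfrak n}$ agree up to $\min\{j,\tilde j,l',\tilde l'\}\ge k+10$, and up to $\min\{j,\tilde j\}$ if $l'=\tilde l'$. In particular the parents are of the same kind.

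*The parents are not guides.* The window markers give $l=\tilde l$ and $\zeta=\tilde\zeta$. Thus Lemma 4(iv) applies to the parents of $\mathfrak n$ and $\tilde{\mathfrak n}$. Since $\mathfrak n,\tilde{\mathfrak n}$ are not in one unit, they must prepare different windows of guides of the same level. Their addresses then agree up to $\min\{j,\tilde j\}$, while by Lemma 4(iv) their markers do not. So $I,\tilde I$ are ordered like these markers. Moreover
$$H\subset-3\chi(\mathfrak n)s_{k-1}+O(s_k),$$
so by (O) the sets $H,\tilde H$ are ordered in the same way.

*The parents are guides.* If $l=\tilde l$, the windows and the units coincide, which is excluded. Say $l<\tilde l$. The addresses agree up to $l-2$, so $I-\tilde I\subset\mu_{l-2}+O(\mu_{l-1})$ is positive. If the shapes differ, then $l-j<\tilde l-\tilde j$, and (O) gives $H>\tilde H$. If they coincide, then $j<\tilde j$, and $H-\tilde H\subset\mu_{j-4}+O(\mu_{j-3})$ is again positive. ∎

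## 6 - Construction of the solution

**Proof of Theorem 2.** Take $T=s_{-1}$. By (5.4), all boxes of stage $k\ge1$ lie in $0<t<T$, and the stages are ordered in time. The scaling $u\mapsto Tu(Tt,Tx)$ moves the blow-up time to 1.

STEP 1: The data. Assign to each mirror a nominal density $\rho$:

- for a guide, $\rho=N/h_{l+3}$;
- for a selector, $\rho=N/h_l$;
- for a preparer whose parents have width $W_0$, $\rho=\varepsilon/W_0$ if the parents are tight, and $\rho=\varepsilon^2/W_0$ otherwise.

Then $\rho|J|=2N$ for thick mirrors, $\rho|J|\lesssim\varepsilon$ for preparers, and $\rho|J|\lesssim\varepsilon^2$ for tight ones. The **front layer** $\Phi$ of a thick mirror is the initial part of $J$ of length $1/\rho$.

Let $\rho'$ be the nominal density of the preparers of $\mathfrak m$, and set $m^0=\rho/\rho'$. These numbers are bounded by a constant $C_\varepsilon$. Every plane of $\mathfrak m$ will initially carry a mass $m$. We take $m=m^0$ for thick mirrors, and leave $m\in[m^0/2,2m^0]$ free for preparers.

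For a guide, a selector, a non-tight preparer and a tight one, $m|J|$ is at most a constant times $N\varepsilon^{-2}g_l$, $N\varepsilon^{-2}h_l$, $\varepsilon^{-1}h_l$ and $\varepsilon h_l$ respectively. In all cases $m|J|\lesssim\varepsilon h_j$. The cargo of a guide of level $l$ contains at most $C^{j-l}$ mirrors of each rank $j\ge l+3$. Summing, we find for every mirror
$$\rho\sum_{\mathfrak n\,\in\,\text{cargo}}m(\mathfrak n)\,|J(\mathfrak n)|\ \lesssim\ \begin{cases}N\varepsilon&\text{for a thick mirror,}\\ N&\text{for a preparer with thick parents,}\\ \varepsilon&\text{for any other preparer.}\end{cases} \tag{6.1}$$

The initial data consist of the following beams.

- Each mirror of stage 1 is a beam $w=\rho$ on $J\times K$, for each of its windows.
- Each mirror $\mathfrak n$ of stage $n\ge2$ starts as if it had just been reflected by a mirror $\mathfrak g$ of stage 0. Namely, $q=m(\mathfrak n)\rho(\mathfrak g)$ on $J(\mathfrak n)\times\Phi(\mathfrak g)$. Here $\mathfrak g$ is the selector of $\mathfrak n$ if $n=2$, and otherwise the guide of level 10 whose cargo contains $\mathfrak n$.

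These data are bounded and compactly supported.

We now run an auxiliary scheme. At each stage $k\ge1$, and for each pair of target signs, we treat the mirrors in increasing order of $J$. For each one we solve the problem of Lemma 2. Here $\bar w$ is the beam of the mirror, restricted to the lanes of its windows, and $\bar p$ is the current $p$-beam on $I\times H$. The transmitted beam replaces $\bar p$.

The reflected beams of thick mirrors are the $p$-beams of stage $k+1$. The reflected beams of preparers are the mirrors of stage $k+1$. There is one artificial modification. When the beam of a preparer has been produced, we multiply it by a constant, so that it equals $\rho$ at a fixed marked point of $J\times K$.

In Steps 2–4 we prove the following bounds by induction on the stage. For a preparer,
$$\rho/2\le\bar w\le2\rho\quad\text{on }J\times K. \tag{6.2}$$
For a thick mirror, for every lane $y$ in its windows and $0\le z\le2N$,
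$$\bar w\le8\rho,\qquad\bar w(b,b+y)\ge c_1\rho\ \text{ on }\Phi,\qquad\int_{\min J}^{\min J+z/\rho}\bar w(b,b+y)\,db\ge c_2\sqrt z-1, \tag{6.3}$$
with absolute constants $c_1,c_2>0$. At stage 1 these bounds are clear.

STEP 2: Reflection on a thick mirror. By (4.1) and (6.1), the beam leaving a thick mirror satisfies the two line integral bounds of Lemma 2 with $\theta=CN\varepsilon$. Different thick mirrors have disjoint sets $J$ and, by Lemma 5(iii), disjoint outgoing lanes. So the same bounds hold for the whole $p$-beam at the beginning of a stage.

In every reflection, (6.1) gives $\nu\theta\lesssim\varepsilon^{1/2}$ and $\rho|J|\nu\lesssim\varepsilon^{1/2}$. The bound on $\int p(a,c)\,da$ persists, by conservation of mass in the planes $c=$ const. By (4.2) and (6.3), a thick mirror reduces the integral of $p$ along a lane of its windows to at most $\theta/2+C\varepsilon^{1/2}\theta\le\theta$. A preparer increases the bound by a factor at most $1+C\varepsilon^{1/2}$, and each lane contains at most four preparers. Hence Lemma 2 applies throughout the stage, and $w\ge\bar w/2$.

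Cut a thick mirror at the depths $z_i=N^{3^{-i}}$, $0\le i\le24R$. In every lane of its windows, the integral of $w$ between two consecutive cuts is at least
$$\tfrac12\big(c_2z_i^{1/2}-1-8z_i^{1/3}\big)\ge|\ln\varepsilon| .$$
A $p$-particle crosses such a layer only if it does not switch there, or if it switches and later switches back. By (4.1), this has probability at most $\varepsilon+2\nu\le\varepsilon^{1/2}$. Inside the mirror the particle stays in $I\times H$, hence in the windows. By the Markov property, from any point of entry,
$$\mathbb P\,(\text{the particle crosses the mirror})\le\varepsilon^{12R}=B^{-12}. \tag{6.4}$$
In the front layer we have $p\gtrsim\bar p$ and $w\gtrsim\rho$. Therefore the reflected beam satisfies
$$q(a,b,\infty)\ge e^{-2\nu}\int pw\,dc\ \gtrsim\ \frac1{|\Phi|}\int\bar p(a,c)\,dc,\qquad b\in\Phi. \tag{6.5}$$

STEP 3: The total loss is small. Follow a particle in a plane of a mirror $\mathfrak n$, with stage $n\ge3$, lead $L$ and rank $j$. At stage $k\le n-3$, exactly one guide of each level
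$$k+10\le l\le\bar l_k:=\min\{L-1,\Lambda_k\}$$
has $\mathfrak n$ in its cargo. Because of the markers $\mu_{l-2}$, these guides lie in order of decreasing level along the direction of motion.

A particle reflected at level $l'$ at stage $k-1$ lies in a window of the guide of level $\min\{l'+2,\bar l_k\}$. A particle which crosses the guide of level $l$ emerges with $c$ in a feeder of some level $l''$. If $l''\in\{l-2,l-1\}$, it lies in a window of the guide of level $l-1$. If $l''\ge l$, it lies in the window with $\eta=0$ of the guide of level $l-3$. So each crossing costs at most three levels, as long as these guides exist.

Let $f_k$ be the number of guides crossed at stage $k$, and define
$$Z_0=0,\qquad Z_k=(Z_{k-1}-1+D_k-D_{k-1})_++3f_k .$$
We have $\bar l_k-\bar l_{k-1}\le1+D_k-D_{k-1}$. Since $L\ge n+8$, we also have $\bar l_k-k-10\ge\min\{D_k,n-3-k\}$. Suppose that
$$Z_k\le\min\{D_k,\ n-3-k\}\qquad\text{for }1\le k\le n-3. \tag{6.6}$$
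By induction, the particle is then reflected at each of these stages, at a level $\ge\bar l_k-Z_k$. At stage $n-3$ this level is $\bar l_{n-3}=j-3$, so the particle reaches the selector of $\mathfrak n$.

Put $\lambda=B^2$. By (6.4), the conditional expectation of $\lambda^{3f_k}$ given the past is at most $1+2\lambda^{-3}$. When $D_k=D_{k-1}$, this gives
$$\mathbb E\lambda^{Z_k}\le(1+2\lambda^{-3})\,(1+\lambda^{-1}\mathbb E\lambda^{Z_{k-1}}).$$
Otherwise $\mathbb E\lambda^{Z_k}\le(1+2\lambda^{-3})\,\mathbb E\lambda^{Z_{k-1}}$. As $D_k$ never increases twice in a row, $\mathbb E\lambda^{Z_k}\le2$ for all $k$. Hence (6.6) fails with probability at most
$$\frac2\lambda\sum_{k=1}^{n-3}\big(\lambda^{-D_k}+\lambda^{-(n-3-k)}\big)\le\frac2\lambda\Big(\sum_{D\ge0}B^{D+1}\lambda^{-D}+2\Big)\lesssim\frac1B\le\varepsilon .$$
This bound is uniform in $n$.

Combining it with (6.4) and (6.5), we see that each plane $a\in J(\mathfrak n)$ leaves the selector with mass $(1-O(\varepsilon))\,m$. The normalized distribution $\pi_a(dc)$ of this mass has density $\gtrsim1/|\Phi|$ on the front layer $\Phi$ of the selector, where $|\Phi|=h_j/N$. For $n=2$ the same holds by the choice of the data.

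STEP 4: Production of a mirror. The planes of $\mathfrak n$ next cross at most four preparers. In each of them, (4.2) and (6.2) give $w=(1+O(\varepsilon^{1/2}))\bar w$. Moreover, $p$ is at least $1-O(\varepsilon)$ times the beam which left the selector, while $\int p\,dc\le m$. So for $(a,b)\in J(\mathfrak n)\times K(\mathfrak n)$, the source $F=pw$ satisfies
$$\rho/8\le\int F\,dc\le8\rho,\qquad F\gtrsim\rho/|\Phi|\quad\text{for }c\in\Phi, \tag{6.7}$$
where $\rho=m^0\rho'$ is the nominal density of $\mathfrak n$. The upper bound also holds for $b\in K^+(\mathfrak n)$.

*Let $\mathfrak n$ be thick.* Fix a lane $b-a=y$ in one of its windows. By Lemma 5(i), no other member of the unit contributes to this lane. By (5.3), $a+y\in K(\mathfrak n)$ for all $a\in J(\mathfrak n)$. Lemma 3 and (6.7) now give (6.3). The constant $c_1$ comes only from the bounds on $\int F\,dc$, and $c_2$ depends only on $c_1$. Thus the constants do not deteriorate in the induction.

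*Let $\mathfrak n$ be a preparer.* Call $\mathfrak n'$ its own preparer, with beam $\bar w'$. Now $\nu\lesssim\varepsilon$, so by (4.1) the beam produced on $J(\mathfrak n)\times K(\mathfrak n)$ is
$$q(a,b,\infty)=\big(1+O(\varepsilon^{1/2})\big)\,m\int\bar w'(b,\,b+c-a)\,\pi_a(dc). \tag{6.8}$$
Let $\Omega(\mathfrak n)=\sup\bar w/\inf\bar w-1$, taken over $J(\mathfrak n)\times K(\mathfrak n)$. It vanishes at stage 1, and is unaffected by the artificial factor. By (6.8),
$$\Omega(\mathfrak n)\le\Omega(\mathfrak n')+C\varepsilon^{1/2}. \tag{6.9}$$

If $\mathfrak n$ is not tight and has stage $\ge3$, Doeblin's argument gives a contraction. Let $\mathfrak n''$ be the preparer of $\mathfrak n'$, and apply (6.8) twice. Up to a constant factor and a relative error $O(\varepsilon^{1/2})$, the beam of $\mathfrak n$ equals
$$\iint\bar w''(d,\,d+c'-b)\,\pi_a(dc)\,\pi_b'(dc'),\qquad d=b+c-a .$$
Since $l>j$, the variables $a,b$ range over sets of diameter $O(h_l)\ll|\Phi|\le|\Phi'|$. Hence the law of $(c+b-a,\ c'-b)$ has density $\gtrsim1/(|\Phi||\Phi'|)$ on a rectangle with sides $|\Phi|/2$ and $|\Phi'|/2$, which does not depend on $(a,b)$. All these averages therefore share a common part of weight $c_3>0$, an absolute constant. It follows that
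$$\Omega(\mathfrak n)\le(1-c_3)\,\Omega(\mathfrak n'')+C\varepsilon^{1/2}. \tag{6.10}$$
Two consecutive preparers are never both tight. Thus (6.9) and (6.10) yield $\Omega\lesssim\varepsilon^{1/2}$, uniformly in the stage. After the normalization at the marked point we obtain (6.2). This completes the induction.

STEP 5: Removal of the artificial factors. Let $\Theta(\mathfrak n)$ be the factor applied to a preparer $\mathfrak n$ of stage $\ge2$. By (6.8) and the bound on $\Omega$,
$$\Theta(\mathfrak n)\,m(\mathfrak n)=\big(1+O(\varepsilon^{1/2})\big)\,m^0(\mathfrak n).$$
Hence $m\mapsto\Theta m$ maps the compact convex set $\prod_{\mathfrak n}[m^0/2,2m^0]$ into itself.

This map is continuous in the product topology. Indeed, suppose that the incoming beams in Lemma 2 converge pointwise, with uniform bounds. Apply Fatou's lemma and Gronwall's inequality to the pointwise $\limsup$ of the differences of the solutions. This shows that the solutions converge at every point. Each $\Theta(\mathfrak n)$ is obtained after finitely many reflections, so it depends continuously on $m$.

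By the Schauder–Tychonoff theorem there is a choice of masses for which all $\Theta(\mathfrak n)=1$. We fix this choice.

STEP 6: There are no other collisions. Let $u$ solve the linear transport equations with our initial data and with the collision terms of all the reflections as sources. To show that $u$ solves (1.1), we check that opposite beams overlap only in the reflections already computed.

Say that a particle has generation $k$ if it leaves a box of stage $k$ as a $q$- or $r$-particle, or is created by an inverse collision in a box of stage $k+1$. The initial beams have generation 0. A particle of generation $k$ moves parallel to the $X_{k+1}$-axis. By (5.4), it has $\sigma_kX_k=3\chi s_k+O(s_{k+1})$ for some colour $\chi$. So colliding particles have the same generation and the same colour.

Let $\sigma$ be the signs attached to this colour. The mirrors of stage $k$ involved are thick mirrors with target signs $\sigma$ and preparers with target signs $\iota_{k+1}\sigma$. There are three possibilities.

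*The $q$-beams of the two types meet.* In the frame $(\sigma,k+1)$ they are the $p$-beams and the mirrors of stage $k+1$. By Lemma 5(ii), they meet only in the boxes. The second alternative of that statement covers the $p$-particles created by inverse collisions. The $w$-particles so created stay in the beam of their mirror.

*A $q$-beam meets an $r$-beam from a mirror of the same type.* For one and the same mirror, this is part of the reflection. A $q$-particle of $\mathfrak m$ has $a\in I$ and $c\ge\inf H$. An $r$-particle of $\tilde{\mathfrak m}\ne\mathfrak m$ has $c\in\tilde H$ and $a\ge\inf\tilde I$. By Lemma 5(iii), they cannot meet. Also, along an $r$-beam $c\asymp-s_{k-1}$, so it does not meet particles created at stage $k+1$.

*The $r$-beams of the two types meet.* In the frame $(\sigma,k)$, those of the thick mirrors lie where $a\ge-Cs_{k+1}$. Those of the preparers have $a\asymp-s_{k-1}$. This is impossible.

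Thus $u$ is the solution of (1.1) for $t<T$.

STEP 7: The rate. The densities created at stage $k$ are at most $C_\varepsilon$ times the largest nominal density of that stage. This follows from (4.1) and (4.2), because parallel beams have bounded overlap, and the increments of $p$ along a sequence of guides are bounded by a geometric series.

Let $k$ be the last stage which has begun at time $t$. Then $T-t\lesssim s_{k-1}$, and
$$\|u(t)\|\le C_\varepsilon\,\varepsilon^{-10(k+D_k)}\le C_\varepsilon\,\varepsilon^{-10k}k^{10/R}\le C_\varepsilon'\,\frac{(1+|\ln(T-t)|)^\kappa}{T-t}.$$
On the other hand, just before stage $k$, each preparer of that stage has density at least $\rho/2\ge\varepsilon^{-10k}$ on a set of positive measure. So $\|u(t)\|_{L^\infty}$ is unbounded as $t\to T-$. By local existence and uniqueness in $L^\infty$, it tends to infinity. ∎

## 7 - The case of continuous data

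The data of Theorem 2 are built from constants on countably many parallelograms. Near each face of the pyramid $\Gamma$, planes with a large mass alternate with empty planes. The smooth data in the second part of Corollary 1 do not have compact support, and their solution may become unbounded only at spatial infinity.

We have not decided whether a continuous solution can have a blow-up point. Lemma 1 shows why this needs a further idea. Suppose that the masses on the four faces of $\Gamma$ eventually fall below $1/2$. By continuity and monotonicity, so do the masses of all nearby planes, and there is no blow-up. Hence a continuous blow-up solution must keep a definite mass on one face up to time $T$, and all planes close enough to that face must initially carry mass as well.

Our estimate (6.1), by contrast, requires most of these planes to be empty. To adapt the construction, one would need a mechanism by which the collisions themselves empty the unwanted planes.

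## References

[1] J. M. Bony, Solutions globales bornées pour les modèles discrets de l'équation de Boltzmann en dimension 1 d'espace, *Actes Journées E.D.P. St. Jean de Monts* (1987).

[2] J. M. Bony, Existence globale à données de Cauchy petites pour les modèles discrets de l'équation de Boltzmann, *Comm. Partial Differential Equations* **16** (1991), 533–545.

[3] A. Bressan and M. Fonte, On the blow-up for a discrete Boltzmann equation in the plane, arXiv:math/0403047 (2004).

[4] P. Gács, Reliable computation with cellular automata, *J. Comput. System Sci.* **32** (1986), 15–78.

[5] H. Hasimoto, Exact solution of a certain semi-linear system of partial differential equations related to a migrating predation problem, *Proc. Japan Acad.* **50** (1974), 623–627.

[6] R. Illner, Examples of non-bounded solutions in discrete kinetic theory, *J. Mécanique Th. Appl.* **5** (1986), 561–571.

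[7] K. T. S. Sobah and A. S. d'Almeida, Global-in-time existence and uniqueness of classical solutions to the unsteady initial-boundary value problem for the four-velocity planar Broadwell model in a rectangular domain, arXiv:2603.18269 (2026).

[8] L. Tartar, Some existence theorems for semilinear hyperbolic systems in one space variable, *Technical Summary Report, Univ. Wisconsin* (1980).
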